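\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pa}{{\parallel}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title{Strong solutions to degenerate stochastic differential equations\\ with a drift of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider stochastic differential equations in $\R^d$ with drift in $L^1_t(BV_\loc)$ and diffusion coefficient in $L^2_t(H^1_\loc)$. We prove pathwise uniqueness among solutions with locally bounded densities, and deduce strong existence and stability from bounds on the Fokker--Planck equation. The noise may degenerate, and nothing is assumed about the divergence of the drift. This extends the theorem of Champagnat and Jabin from $W^{1,1}$ to $BV$ drifts, and the uniqueness theorem of Bianchini and Bonicatto from ordinary to stochastic equations. The proof combines a bound on the law of a solution conditioned on the noise with an estimate on the crossings of conditionally independent solutions.
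\end{abstract}

\section{Introduction}

This paper concerns the stochastic differential equation (SDE)
\begin{equation}\label{sde}
dX_t=F(t,X_t)\,dt+\sigma(t,X_t)\,dW_t,\qquad X_0=\xi,
\end{equation}
in $\R^d$, $d\ge1$, on a time interval $[0,T]$. The coefficients $F$ and $\sigma$ are Borel, with values in $\R^d$ and $\R^{d\times r}$. The process $W$ is an $r$-dimensional Brownian motion for a filtration $(\mathcal F_t)$ satisfying the usual conditions, and $\xi$ is $\mathcal F_0$-measurable. With $a=\frac12\sigma\sigma^*$, the associated Fokker--Planck equation is
\begin{equation}\label{pde}
\partial_tu+\nabla\cdot(Fu)=\nabla^2:(au),\qquad u_{t=0}=u^0 .
\end{equation}

A solution to \eqref{sde} is a continuous adapted process with $\int_0^T(|F|+|\sigma|^2)(t,X_t)\,dt<\infty$ a.s.\ that satisfies the equation in integral form. Its \emph{marginals} are the laws $u_t$ of $X_t$. It is \emph{strong} if it is adapted to the completed filtration of $(\xi,W)$. \emph{Pathwise uniqueness} holds in a class of solutions if two members of the class with the same $\xi$ and $W$ are indistinguishable. A solution to \eqref{pde} always means a weakly continuous curve of probability measures that solves it in the sense of distributions.

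For uniformly elliptic $a$, the noise compensates for a lack of regularity of $F$; see for instance \cite{KR,Zh11}. Without ellipticity, a result on \eqref{sde} must contain the case $\sigma=0$. In that case, flows with bounded densities are unique for Sobolev fields by DiPerna and Lions \cite{DL}, and for $BV$ fields with absolutely continuous divergence by Ambrosio \cite{Am}. Bianchini and Bonicatto \cite{BB} allowed the divergence to be a singular measure, and so proved Bressan's compactness conjecture \cite{Br}. Ambrosio, Bianchini, Renzi and Vitillaro \cite{ABRV} recently derived from the same construction the uniqueness of bounded nonnegative solutions under a one-sided compression condition.

For degenerate and rough $\sigma$, Le Bris and Lions \cite{LBL} studied \eqref{pde} by renormalization, and the estimates of Crippa and De Lellis \cite{CD} were carried over to \eqref{sde} in \cite{Zh10,FLT,RZ}. Our starting point is the theorem of Champagnat and Jabin \cite[Theorem 1.1]{CJ}. Its endpoint case gives strong existence and pathwise uniqueness among solutions with bounded densities when $F\in L^1_t(W^{1,1})$ and $\sigma\in L^2_t(H^1)$. These authors point out that their method does not reach $BV$ drifts. Grube \cite{Gr} later obtained a local version, for $F\in L^1_t(W^{1,1}_\loc)$. Li and Mu \cite{LM} treat partially fractional drifts and drifts whose gradient is a singular integral.

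The results we know for $BV$ drifts and degenerate noise all restrict the divergence. Figalli \cite{Fi} and Zhang \cite{Zh10} also take $\sigma$ independent of $x$, and Li and Luo \cite{LL} take $\sigma$ of class $C^{3+\delta}$. Luo \cite{Lu} allows a Sobolev $\sigma$, and proves well-posedness of the Fokker--Planck equation by commutator estimates.

We show that $W^{1,1}$ can be replaced by $BV$ in the theorem of \cite{CJ}, with no additional hypothesis. The existence part is stated in terms of the approximations
\begin{equation}\label{sden}
dX^n_t=F_n(t,X^n_t)\,dt+\sigma_n(t,X^n_t)\,dW_t,\qquad X^n_0=\xi,
\end{equation}
whose marginals are denoted by $u_n$ and whose coefficients satisfy
\begin{equation}\label{approx}
|F_n|+|\sigma_n|\le C(1+|x|),\qquad (F_n,\sigma_n)\to(F,\sigma)\ \text{ in }L^1_\loc([0,T]\times\R^d),
\end{equation}
with $C$ independent of $n$. In the usual function spaces, the result reads as follows.

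\begin{thm}\label{thm:intro}
Let $d\ge1$, $1\le p<\infty$ and $1\le q\le\infty$, with conjugate exponents $p',q'$. Assume that $\sigma\in L^{2q}_t(W^{1,2p}_\loc)$ and
\[
F\in L^q_t(BV_\loc)\ \text{ if }p=1,\qquad F\in L^q_t(W^{1,p}_\loc)\ \text{ if }p>1 .
\]
\begin{description}
\item[\textmd{(i)}] Existence: Suppose that there are smooth $F_n,\sigma_n$ satisfying \eqref{approx} for which $(u_n)$ is bounded in $L^{q'}_t(L^{p'}_\loc)$. Then \eqref{sde} has a strong solution $X$ with marginals in $L^{q'}_t(L^{p'}_\loc)$, and $\sup_{t\le T}|X^n_t-X_t|\to0$ in probability. If $F_n,\sigma_n$ are uniformly bounded, the convergence holds in $L^k(\Omega)$ for all $k<\infty$.
\item[\textmd{(ii)}] Uniqueness: Pathwise uniqueness holds among the solutions to \eqref{sde} with marginals in $L^{q'}_t(L^{p'}_\loc)$.
\end{description}
\end{thm}

The new case is $p=1$.\footnote{Numbers in \cite{CJ} refer to the arXiv version of March 2013. Read literally, the hypotheses of its Theorem 1.1(i) with $p=1$ allow a limit $F$ that is only $BV$. The proof given there applies the de la Vall\'ee Poussin criterion to $\nabla F$, and so needs $F(t,\cdot)\in W^{1,1}$.} There $DF$ and $\nabla\cdot F$ may have jump and Cantor parts, and $\sigma$ may be discontinuous and may vanish. For $1<p<\infty$ we recover \cite[Theorem 1.1]{CJ} in local form; the omitted value $p=\infty$ is the classical Lipschitz case.

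The theorem is not obtained by applying \cite{BB} to each realization of the noise. A coefficient $\sigma\in H^1$ provides no smooth change of variables that removes the noise, and a bound on $u$ only controls an average over the noise. Our proof does not use the theorem of \cite{BB}. For $\sigma=0$ it gives a short new proof of Bressan's compactness conjecture.

Section~\ref{sec:results} states a more general theorem, in which the norms are weighted by the marginals. It also gives the two propositions on which that theorem rests, some consequences, and the plan of the proofs.

\section{Statement of the results}\label{sec:results}

Throughout the paper we assume that
\begin{equation}\label{standing}
F\in L^1_t(BV_\loc),\qquad \sigma\in L^2_t(W^{1,1}_\loc).
\end{equation}
Here $f\in L^q_t(E_\loc)$ means that $t\mapsto\|f(t,\cdot)\|_{E(B_R)}$ is in $L^q(0,T)$ for every ball $B_R=B(0,R)$. We write $F_t=F(t,\cdot)$, $DF_t$ for its derivative in $x$, and $D^sF_t$ for the singular part of this measure. Balls are open and matrices carry the Euclidean norm. Unless stated otherwise, constants $C$ in estimates depend only on $d$.

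\subsection{Norms and admissible marginals}

For a nonnegative measure or function $\mu$ on $\R^d$ and $\eps>0$, set
\[
A_\eps\mu(x)=\frac1\eps\int_{B(x,\eps)}\frac{\mu(dz)}{|x-z|^{d-1}} .
\]
This is the convolution with an even kernel whose integral $c_d$ does not depend on $\eps$. Let $M$ be the maximal operator over balls of radius at most $1$. Splitting the ball into dyadic annuli, or at radius $1$, gives
\begin{equation}\label{AM}
A_\eps\mu\le C\,M\mu\quad(\eps\le1),\qquad A_\eps\mu\le A_1\mu+\mu(\R^d)\quad(\eps>1).
\end{equation}
For a measurable family $u=(u_t)$ of probability measures and $R>0$, define
\begin{align}
\|\sigma\|^2_{H^1_R(u)}&=\int_0^T\!\!\int_{B_R}\big(|\sigma_t|^2+(M|\nabla\sigma_t|)^2\big)\,du_t\,dt,\label{H1}\\
\|F\|_{BV_R(u)}&=\int_0^T\sup_{0<\eps\le1}\int_{B_R}\big(|F_t|+A_\eps|DF_t|\big)\,du_t\,dt.\label{BV}
\end{align}
The first quantity is the local form of the norm $H^1(u)$ of \cite{CJ}. In the second, the supremum over scales is outside the integral in $x$. For this reason \eqref{BV} is finite for every $F\in L^1_t(BV_\loc)$ when $u$ is locally bounded.

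\begin{defi}
The family $u$ is \emph{admissible} if $u_t$ is absolutely continuous for a.e.\ $t$, and \eqref{H1} and \eqref{BV} are finite for every $R$.
\end{defi}

The initial law is allowed to be singular.

\subsection{General results on strong solutions}

\begin{thm}\label{thm:main}
Assume \eqref{standing}.
\begin{description}
\item[\textmd{(i)}] Existence: Let $u$ be an admissible solution to \eqref{pde} such that
\begin{equation}\label{growth}
\int_0^T\!\!\int_{\R^d}\Big(\frac{|F|}{1+|x|}+\frac{|\sigma|^2}{1+|x|^2}\Big)\,du_t\,dt<\infty .
\end{equation}
Then, for every $W$ and every $\xi$ of law $u^0$, \eqref{sde} has a strong solution with marginals $u$.
\item[\textmd{(ii)}] Uniqueness: Pathwise uniqueness holds among the solutions to \eqref{sde} with admissible marginals.
\item[\textmd{(iii)}] Stability: Let $X^n$ solve \eqref{sden}, with Borel coefficients satisfying \eqref{approx}. Suppose that the $u_n$ are uniformly integrable functions on $[0,T]\times\R^d$ and that all their weak $L^1$ limit points are admissible. Then $X^n$ converges in probability, uniformly on $[0,T]$, to a solution to \eqref{sde} with admissible marginals.
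\end{description}
\end{thm}

The general criteria of \cite[Theorem 2.4]{CJ} and \cite{Gr} use a different norm for the drift, denoted $W^{\phi,weak}(u)$ in \cite{CJ}. It is infinite as soon as $F$ jumps across a hypersurface near which $u$ is bounded below. On the other hand, \cite[Theorem 2.4]{CJ} applies to some singular marginals, so neither criterion contains the other. We also do not address the one-dimensional result of \cite{CJ} for $\sigma\in H^{1/2}$.

Absolute continuity cannot be dropped from Theorem~\ref{thm:main}. Take $d=2$, $\sigma=0$,
\[
F(x)=\big(1,\ \mathrm{sign}(x_2)\ind_{x_1>0}\big),
\]
and $\xi$ uniform on $[-1,0]\times\{0\}$. Both $X^\pm_t=(\xi_1+t,\pm(\xi_1+t)^+)$ are solutions. At the points $x$ of their trajectories, $A_\eps|DF|(x)\le C\eps^{-1}\log(2\eps/|x_1|)\ind_{|x_1|<\eps}$. Since $\xi_1+t$ has a bounded density, \eqref{BV} is finite for both.

Uniqueness follows from two propositions, which we state for stopped processes. A \emph{stopped pair} is a triple $Z=(X,Y,\zeta)$, where $\zeta\le T$ is a stopping time and $X,Y$ are continuous adapted processes with $X_0=Y_0$ and
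\[
U_t=U_0+\int_0^{t\wedge\zeta}F(s,U_s)\,ds+\int_0^{t\wedge\zeta}\sigma(s,U_s)\,dW_s,\qquad U\in\{X,Y\}.
\]
It has \emph{conditional densities bounded by $K$} if, for every $t$ and every Borel set $B$,
\begin{equation}\label{D}
\PP(U_t\in B,\ t<\zeta\mid W)\le K|B|\quad\text{a.s.},\qquad U\in\{X,Y\}.
\end{equation}

The first proposition shows that \eqref{D} can be achieved by stopping earlier on an event of small probability.

\begin{prop}\label{prop:density}
Let $F\in L^1_t(BV(\R^d))$ and $\sigma\in L^2_t(W^{1,1}(\R^d))$, and set
\begin{equation}\label{g}
g_\eps(t,x)=A_\eps|DF_t|(x)+\Big(\sup_{\eps'>0}A_{\eps'}|\nabla\sigma_t|(x)\Big)^2 .
\end{equation}
Let $(X,Y,\zeta)$ be a stopped pair. For $U\in\{X,Y\}$, assume that $\PP(U_t\in\cdot\,,\ t<\zeta)$ is absolutely continuous for $t=0$ and for a.e.\ $t$, and that
\begin{equation}\label{Lambda}
\sup_{\eps>0}\EE\int_0^\zeta g_\eps(t,U_t)\,dt<\infty .
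\end{equation}
Then for every $\alpha>0$ there are $K<\infty$ and a stopping time $\zeta'\le\zeta$ such that $\PP(\zeta'<\zeta)\le\alpha$ and the pair stopped at $\zeta'$ has conditional densities bounded by $K$.
\end{prop}

The second shows that under \eqref{D} the two paths never separate.

\begin{prop}\label{prop:branch}
Let $F\in L^1_t(BV(\R^d))$, and let $(X,Y,\zeta)$ be a stopped pair with bounded conditional densities. Assume that a Borel function $h$ with values in $[0,\infty]$ satisfies
\begin{equation}\label{h}
\begin{gathered}
|\sigma(t,x)-\sigma(t,y)|\le(h(t,x)+h(t,y))\,|x-y|\quad\text{for all $t$ and }x\ne y,\\
\EE\int_0^\zeta\big(h^2(t,X_t)+h^2(t,Y_t)\big)\,dt<\infty .
\end{gathered}
\end{equation}
Then $X=Y$ a.s.
\end{prop}

Here is the idea of Proposition~\ref{prop:branch}. Separation can only occur on the singular part of $DF$. By Alberti's theorem \cite{Al}, in suitable coordinates only the entry $\partial_1F_1$ matters there, so the relative motion is almost one-dimensional. Independent copies of the solution, driven by the same noise, then rarely cross. But two pairs that start closed and open into nearly the same position are forced to cross. Opening pairs are therefore sparse in space, too sparse for $DF$ to open them.

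Several ingredients come from earlier work. Controlling crossings of trajectories by the flux through small cylinders adapted to the rank-one direction is the idea of Bianchini and Bonicatto \cite{BB}. Their cylinders are deformed by an approximate flow; ours are fixed sets for the difference of two paths. The anisotropic rescaling goes back to Bouchut \cite{Bo} and Ambrosio \cite{Am}, with Lagrangian versions in \cite{HL,Ng}. Working at a single scale of $|X-Y|$ follows the uniqueness proof of \cite{CJ}. Densities of stochastic flows were estimated in \cite{Zh10,FLT}, under boundedness or exponential integrability conditions on divergences. To our knowledge, Proposition~\ref{prop:density} and the sparseness argument (Lemmas~\ref{lem:geom} and~\ref{lem:fixed}) are new.

\subsection{Consequences}

Two solutions to \eqref{pde} can be realized with the same $\xi$ and $W$ by Theorem~\ref{thm:main}(i), and then compared by (ii). This is the scheme of \cite{RZ}, and it gives the following.

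\begin{cor}\label{cor:FP}
For each $u^0$, \eqref{pde} has at most one admissible solution satisfying \eqref{growth}. In particular, if $F\in L^1_t(BV_\loc)$ and $\sigma\in L^2_t(H^1_\loc)$ grow at most linearly, it has at most one solution in $L^\infty_t(L^\infty_\loc)$.
\end{cor}

For $d\geq2$ the second statement is sharp in three respects, already when $\sigma=0$. One cannot replace $BV$ by $W^{s,1}$ with $s<1$ \cite{DL}. One cannot drop the integrability in time of the $BV$ norm \cite{De}. And one cannot replace $L^\infty_\loc$ by $L^k_\loc$ with $k<\infty$ \cite{BCK}.

The bound on $u$ may come from any method. The maximum principle gives a condition on the coefficients alone.

\begin{cor}\label{cor:max}
Let $F\in L^1_t(BV_\loc)$ and $\sigma\in L^2_t(H^1_\loc)$, with $(|F|+|\sigma|)/(1+|x|)$ bounded. Assume that
\begin{equation}\label{div}
\nabla^2:a-\nabla\cdot F\le c(t)
\end{equation}
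in the sense of distributions, for some nonnegative $c\in L^1(0,T)$. If $u^0\in L^\infty$, then \eqref{sde} has a strong solution with bounded marginals. It is pathwise unique among solutions with marginals in $L^\infty_t(L^\infty_\loc)$.
\end{cor}

An example is the kinetic system in $\R^{2d}$
\[
dX_t=V_t\,dt,\qquad dV_t=F(t,X_t)\,dt+\sigma(t,X_t)\,dW_t ,
\]
for which the left side of \eqref{div} vanishes. Forces in $L^1_t(BV_\loc)$ with at most linear growth are thus allowed, with any $\sigma\in L^\infty\cap L^2_t(H^1_\loc)$. The corresponding result of \cite{CJ} requires $F\in L^1_t(W^{1,1})$.

Drifts that violate \eqref{div} arise from shocks. Let $\sigma$ be a constant matrix of any rank, let $b:\R\to\R^d$ be smooth, and let $u^0\in BV\cap L^\infty$ be a probability density. The entropy solution of
\begin{equation}\label{cl}
\partial_tu+\nabla\cdot(u\,b(u))=a:\nabla^2u
\end{equation}
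is a curve of probability densities, continuous in $L^1$ and bounded in $L^\infty\cap BV$ \cite{VH,CP}. Hence $u$ is admissible for $F=b(u)$, and Theorem~\ref{thm:main} yields the following.

\begin{cor}
Let $u$ be the entropy solution of \eqref{cl} and let $\xi$ have law $u^0$. The equation $dX_t=b(u(t,X_t))\,dt+\sigma\,dW_t$, $X_0=\xi$, has a strong solution such that $X_t$ has density $u(t,\cdot)$ for all $t$. It is pathwise unique among solutions with locally bounded marginals.
\end{cor}

Finally, let $\sigma_n=0$. Let $F_n$ be smooth and bounded in $L^\infty\cap BV_\loc([0,T]\times\R^d)$, with flows whose Jacobians are bounded below by a positive constant. Along a subsequence, $F_n$ converges in $L^1_\loc$ to a $BV_\loc$ field. Theorem~\ref{thm:intro}(i), with $p=q=1$ and $\xi$ uniform on a ball, shows that the flows converge in $L^1_\loc$ along this subsequence. This is Bressan's compactness conjecture, first proved in \cite{BB}.

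\medskip

Section~\ref{sec:tech} collects three elementary lemmas. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from Propositions~\ref{prop:density} and~\ref{prop:branch}, which are proved in Sections~\ref{sec:density} and~\ref{sec:branch}. Corollary~\ref{cor:max} is proved in Section~\ref{sec:max}, and Theorem~\ref{thm:intro} in the Appendix.

\section{Technical results}\label{sec:tech}

\subsection{Difference estimates}

We call $x$ a Lebesgue point of $f$ if the averages of $|f-f(x)|$ on $B(x,\eps)$ tend to $0$. The following is a variant of the classical inequalities used in \cite{Ja,CJ}.

\begin{lem}\label{lem:diff}
Let $x,y$ be Lebesgue points of $f\in BV_\loc(\R^d)$. If $\ell\ge2$ and $|x-y|\le(\ell-1)\eps$, then
\begin{equation}\label{asym}
|f(x)-f(y)|\le C\eps\,\big(A_\eps|Df|(x)+\ell^{d+1}A_{\ell\eps}|Df|(y)\big).
\end{equation}
In particular, if $|x-y|\le\eps$,
\begin{equation}\label{sym}
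|f(x)-f(y)|\le C\eps\,\big(A_{2\eps}|Df|(x)+A_{2\eps}|Df|(y)\big).
\end{equation}
\end{lem}

\begin{proof}
For $d\ge2$, Poincar\'e's inequality on the balls $B(x,2^{-k}\eps)$ gives
\[
\frac1{|B_\eps|}\int_{B(x,\eps)}|f-f(x)|\le C\sum_{k\ge0}(2^{-k}\eps)^{1-d}\,|Df|\big(B(x,2^{-k}\eps)\big)\le C\eps A_\eps|Df|(x).
\]
For $d=1$ the left side is at most $|Df|(B(x,\eps))=\eps A_\eps|Df|(x)$. Now average the inequality $|f(x)-f(y)|\le|f(x)-f(z)|+|f(z)-f(y)|$ over $z\in B(x,\eps)$. Since $B(x,\eps)\subset B(y,\ell\eps)$, this gives \eqref{asym}. For \eqref{sym}, take $\ell=2$ and use $A_\eps\le2A_{2\eps}$.
\end{proof}

The set of $(t,x)$ such that $x$ is not a Lebesgue point of both $F_t$ and $\sigma_t$ is Lebesgue negligible. We only apply the lemma along processes whose marginals are absolutely continuous for a.e.\ $t$, so this set plays no role.

We also use the standard bound on translations (see \cite{AFP} for background on $BV$ functions). If $O$ and $O'$ are open and $O+sv\subset O'$ for all $s\in[0,1]$, then
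\begin{equation}\label{transl}
\int_O|f(x+v)-f(x)|\,dx\le\sum_{j=1}^d|v_j|\,|D_jf|(O').
\end{equation}

\subsection{Displacements of It\^o processes}

Let $V$ be a continuous path, $H\subset[0,T]$ and $c>0$. We say that $V$ \emph{moves by more than $c$ within $H$} if there are $s<t$ such that $|V_t-V_s|>c$ and almost every point of $(s,t)$ is in $H$. The times $s,t$ can be taken rational, so this is a measurable condition.

\begin{lem}\label{lem:move}
Let $dV_t=b_t\,dt+\beta_t\,dW_t$, let $H$ be a progressively measurable set of times, and let $G$ be any event. Then
\[
\PP\big(G\cap\{V\text{ moves by more than $c$ within }H\}\big)
\le\frac2c\,\EE\Big[\ind_G\int_H|b_t|\,dt\Big]+\frac{16}{c^2}\,\EE\int_H|\beta_t|^2\,dt .
\]
\end{lem}

\begin{proof}
Such a move forces $\int_H|b_t|\,dt>c/2$ or $\sup_t|\int_0^t\ind_H\beta\,dW|>c/4$. Apply Markov's inequality on $G$ in the first case, and Doob's inequality in the second.
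\end{proof}

The event $G$ may depend on the whole path of $W$. This will be needed below.

\subsection{Conditionally independent copies}

A stopped pair $Z$ takes values in the Polish space of triples formed by two continuous paths with the same starting point and a time in $[0,T]$. Let $\QQ_w$ be a regular conditional law of $Z$ given $W=w$, and let $\PP_W$ be the Wiener measure. The next lemma is the construction of Yamada and Watanabe \cite{YW}.

\begin{lem}\label{lem:copies}
If $\Gamma$ is an event determined by $(X_s,Y_s,\ind_{\zeta\le s})_{s\le t}$, then $\QQ_W(\Gamma)$ is a.s.\ a function of $(W_s)_{s\le t}$. Let $(W,Z^1,Z^2,\dots)$ have law $\PP_W(dw)\,\QQ_w(dz^1)\,\QQ_w(dz^2)\cdots$. Then $W$ is a Brownian motion, and each $Z^i$ is a stopped pair, for the augmented filtration generated by $W$ and all the processes $(X^i_t,Y^i_t,\ind_{\zeta^i\le t})$.
\end{lem}

\begin{proof}
The increments of $W$ after time $t$ are independent of $\mathcal F_t$, which gives the first claim. If $\Gamma_1,\dots,\Gamma_n$ are such events, then $\PP(Z^i\in\Gamma_i\text{ for all }i\mid W)=\prod_i\QQ_W(\Gamma_i)$ is a function of $(W_s)_{s\le t}$. By a monotone class argument, the increments of $W$ after $t$ are independent of the joint past. Finally, $(W,Z^i)$ has the law of $(W,Z)$, so it satisfies the same integral equations.
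\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We start with uniqueness, on which the other two parts rely.

\subsection{Uniqueness}

Let $X,Y$ be solutions with admissible marginals and $X_0=Y_0$. Fix $R$, and stop both at
\[
\zeta=T\wedge\inf\{t:\ |X_t|\vee|Y_t|\ge R\}.
\]
Since $R$ is arbitrary, it suffices to show that the stopped processes, still denoted by $X,Y$, coincide.

Multiply $F$ and $\sigma$ by a function in $C_c^\infty(\R^d)$ equal to $1$ on $B_{R+2}$. Then $(X,Y,\zeta)$ is a stopped pair for the new coefficients, which lie in $L^1_t(BV(\R^d))$ and $L^2_t(W^{1,1}(\R^d))$. Define $g_\eps$ from them by \eqref{g}. By admissibility and \eqref{AM}, there is $\gamma\in L^1(0,T)$ such that
\begin{equation}\label{gamma}
\EE\big[(g_\eps(t,X_t)+g_\eps(t,Y_t))\,\ind_{t<\zeta}\big]\le\gamma(t)\qquad\text{for all }\eps>0 .
\end{equation}
This gives \eqref{Lambda}. By \eqref{sym} it also gives \eqref{h}, with $h=C\sup_\eps A_\eps|\nabla\sigma|$ modified to be $+\infty$ on a negligible set.

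Let $\tau=\inf\{t:X_t\ne Y_t\}$, with $\inf\emptyset=\infty$, and let $s\in(0,T)$. On $\{\tau<s\}$, for all small $\eps$, the process $X-Y$ moves by more than $\eps/2$ within $\{t<s\wedge\zeta:\ |X_t-Y_t|\le\eps\}$. Lemma~\ref{lem:move}, \eqref{sym}, \eqref{gamma} and Fatou's lemma give
\begin{equation}\label{early}
\PP(\tau<s)\le C\int_0^s\gamma(t)\,dt .
\end{equation}

Choose $s$ at which both original marginals are absolutely continuous, and let $\Gamma=\{\tau\ge s\}\in\mathcal F_s$. Then
\[
\big(\ind_\Gamma X_{s+\cdot},\ \ind_\Gamma Y_{s+\cdot},\ \ind_\Gamma(\zeta-s)^+\big)
\]
is a stopped pair on $[0,T-s]$, for the shifted coefficients and the Brownian motion $W_{s+\cdot}-W_s$. It satisfies the assumptions of Proposition~\ref{prop:density}. By Proposition~\ref{prop:branch}, its two paths agree up to the time $\zeta'$ given there, and hence everywhere with probability at least $1-\alpha$. As $\alpha$ is arbitrary, $\tau=\infty$ a.s.\ on $\Gamma$. Thus $\PP(\tau<\infty)=\PP(\tau<s)$. Letting $s\to0$ in \eqref{early} proves (ii).

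\subsection{Existence}

We follow the route of \cite{Gr}. The superposition principle \cite[Theorem 1.1]{BRS} applies to any solution $u$ to \eqref{pde} such that $F$ and $a$ are locally integrable, and $(|a|+|F\cdot x|)/(1+|x|^2)$ is integrable, for $du_t\,dt$. It states that $u$ is the family of marginals of a solution to the martingale problem. By \eqref{growth}, there is therefore a solution $(X,W)$ to \eqref{sde} with marginals $u$, on some probability space.

Take two copies of $X$ that are conditionally independent given $(X_0,W)$. The proof of Lemma~\ref{lem:copies}, with $(X_0,W)$ in place of $W$, shows that they are solutions for a common filtration. By (ii) they coincide. So the conditional law of $X$ is a Dirac mass: $X=\Phi(X_0,W)$ for a measurable $\Phi$. By the same proof, $X_t$ is a.s.\ a function of $X_0$ and $(W_s)_{s\le t}$. On any other space, $\Phi(\xi,W)$ is the required strong solution.

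\subsection{Stability}

We use the argument of Gy\"ongy and Krylov \cite{GK}. Linear growth gives
\begin{equation}\label{moments}
\EE\big[\sup_t|X^n_t|^4\,\big|\,\xi\big]\le C'(1+|\xi|^4),\qquad
\EE\big[|X^n_t-X^n_s|^4\,\big|\,\xi\big]\le C'(1+|\xi|^4)\,|t-s|^2,
\end{equation}
with $C'$ independent of $n$. So the laws of the $X^n$ are tight. Let $n_k,m_k\to\infty$. After extraction, Skorokhod's theorem provides copies $(\hat X^k,\hat Y^k,\hat W^k)$ of $(X^{n_k},X^{m_k},W)$ that converge a.s., uniformly in time, to some $(\hat X,\hat Y,\hat W)$ with $\hat X_0=\hat Y_0$. By the Dunford--Pettis theorem, the marginals of $\hat X$ and $\hat Y$ are weak $L^1$ limit points of $(u_n)$. They are therefore admissible.

For every bounded continuous $\bar F$ and all $N,R>0$,
\[
\EE\int_0^T1\wedge|F_n-\bar F|(t,X^n_t)\,dt\le N\|F_n-\bar F\|_{L^1([0,T]\times B_R)}+\iint_{\{u_n>N\}\cup\{|x|\ge R\}}u_n .
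\]
The analogous bound holds for $F$ and $\hat X$. Choose $N$ and $R$ large, and then $\bar F$ close to $F$ in $L^1([0,T]\times B_R)$. It follows that $F_{n_k}(t,\hat X^k_t)\to F(t,\hat X_t)$ in measure for $dt\otimes\PP$. The same holds for $\sigma$.

Let $\mathcal M^k=\hat X^k-\hat X^k_0-\int_0^\cdot F_{n_k}(t,\hat X^k_t)\,dt$, and consider
\[
\mathcal M^k,\qquad \mathcal M^k\otimes \mathcal M^k-\int_0^\cdot\sigma_{n_k}\sigma_{n_k}^*(t,\hat X^k_t)\,dt,\qquad \mathcal M^k\otimes\hat W^k-\int_0^\cdot\sigma_{n_k}(t,\hat X^k_t)\,dt .
\]
After multiplication by $\chi(\hat X^k_0)$, with $\chi\in C_c(\R^d)$, these are martingales for the filtration of the triple. They are bounded in $L^2$ by \eqref{moments} and converge in probability. Their limits are thus martingales for the filtration of $(\hat X,\hat Y,\hat W)$, for which $\hat W$ is a Brownian motion. If $\mathcal M=\lim\mathcal M^k$, the local martingale $\mathcal M-\int_0^\cdot\sigma(t,\hat X_t)\,d\hat W_t$ then has zero quadratic variation. So $\hat X$ solves \eqref{sde}, and so does $\hat Y$.

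By (ii), $\hat X=\hat Y$. Hence $(X^n)$ is a Cauchy sequence for uniform convergence in probability. Its limit $X$ is adapted, and $(X,W)$ has the law of $(\hat X,\hat W)$. This proves (iii).

\section{Proof of Proposition~\ref{prop:density}}\label{sec:density}

It is enough to treat $X$, and then take the minimum of the stopping times obtained for $X$ and $Y$ with $\alpha/2$. Let $\Lambda$ be the supremum in \eqref{Lambda}.

Let $\varphi(z)=c\,e^{-\sqrt{1+|z|^2}}$, with $c$ such that $\int\varphi=1$, and let $\varphi_\eps=\eps^{-d}\varphi(\cdot/\eps)$. This kernel satisfies
\begin{equation}\label{kernel}
\eps|\nabla\varphi_\eps|+\eps^2|\nabla^2\varphi_\eps|\le C\varphi_\eps .
\end{equation}
We follow the smoothed conditional density along the solution. Set
\[
\rho_t=\QQ_W(X_t\in\cdot\,,\ t<\zeta),\qquad N^\eps_t=(\varphi_\eps*\rho_t)(X_t),\qquad S^\eps_t=\sup_{s\le t}N^\eps_s\,\ind_{s<\zeta}.
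\]
The process $N^\eps$ is right-continuous by dominated convergence, and adapted by Lemma~\ref{lem:copies}. The measure $\rho_0$ is deterministic and has a density, also denoted by $\rho_0$.

\begin{lem}\label{lem:tail}
For all $\eps>0$ and $K>1$,
\[
\PP(S^\eps_T>K)\le\rho_0\big(\varphi_\eps*\rho_0\ge\sqrt K\big)+\frac{C(\Lambda+\sqrt\Lambda)}{\log K}.
\]
\end{lem}

\begin{proof}
Take $n$ of the copies given by Lemma~\ref{lem:copies}, and call the index $i$ \emph{alive} at time $t$ if $t<\zeta^i$. For $i,j$ alive, let
\[
N^{i,n}_t=\frac1n\sum_{j\text{ alive}}\varphi_\eps(X^i_t-X^j_t),\qquad p_{ij}=\frac{\varphi_\eps(X^i_t-X^j_t)}{nN^{i,n}_t},
\]
so that $\sum_jp_{ij}=1$. Let
\[
G^i_t=\sum_{j\text{ alive}}p_{ij}\Big(\frac{|F(t,X^i_t)-F(t,X^j_t)|}{\eps}+\frac{|\sigma(t,X^i_t)-\sigma(t,X^j_t)|^2}{\eps^2}\Big)
\]
if $i$ is alive, and $G^i_t=0$ otherwise.

On $[0,\zeta^i)$, the process $N^{i,n}$ is at least $\varphi_\eps(0)/n$. It has finitely many jumps, all negative. It\^o's formula and \eqref{kernel} therefore give, for $t<\zeta^i$,
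\begin{equation}\label{ito}
\log N^{i,n}_t\le\log N^{i,n}_0+C\int_0^tG^i_s\,ds+\mathcal M^i_t,
\end{equation}
where $\mathcal M^i_0=0$ and
\[
d\mathcal M^i_t=\ind_{t<\zeta^i}\sum_{j\text{ alive}}p_{ij}\,\nabla\log\varphi_\eps(X^i_t-X^j_t)\cdot\big(\sigma(t,X^i_t)-\sigma(t,X^j_t)\big)\,dW_t .
\]
We have dropped the nonpositive term $-\frac12\langle\mathcal M^i\rangle_t$. By Jensen's inequality, $d\langle \mathcal M^i\rangle_t\le CG^i_t\,dt$.

Let $\ell_{ij}$ be the integer $\ell\ge2$ such that $(\ell-2)\eps\le|X^i_t-X^j_t|<(\ell-1)\eps$. By \eqref{asym}, for a.e.\ $(t,\omega)$ and $i$ alive,
\begin{equation}\label{row}
G^i_t\le Cg_\eps(t,X^i_t)+C\sum_{j\text{ alive}}p_{ij}\,\ell_{ij}^{2d+2}\,g_{\ell_{ij}\eps}(t,X^j_t).
\end{equation}
To sum over $i$, we claim that for each alive $j$ and each $\ell$,
\begin{equation}\label{column}
\sum_{i\text{ alive},\ \ell_{ij}=\ell}p_{ij}\le C\ell^de^{-\ell}.
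\end{equation}
Indeed, cover $B(X^j_t,\ell\eps)$ by $C\ell^d$ cubes of side $\eps$. If a cube contains $k\ge1$ alive particles, each of them has $nN^{i,n}_t\ge k\eps^{-d}/C$. Those with $\ell_{ij}=\ell$ also have $\varphi_\eps(X^i_t-X^j_t)\le C\eps^{-d}e^{-\ell}$. So each cube contributes at most $Ce^{-\ell}$, which proves \eqref{column}.

From \eqref{row} and \eqref{column},
\[
\sum_iG^i_t\le C\sum_{j\text{ alive}}\ \sum_{\ell\ge1}\ell^{3d+2}e^{-\ell}\,g_{\ell\eps}(t,X^j_t).
\]
The copies are exchangeable, so $\EE\int_0^TG^1_t\,dt\le C\Lambda$. Doob's inequality then gives $\EE\sup_t|\mathcal M^1_t|\le C\sqrt\Lambda$. By \eqref{ito} and Markov's inequality,
\[
\PP\Big(\sup_{t}N^{1,n}_t\ind_{t<\zeta^1}>K\Big)\le\PP\big(\zeta^1>0,\ N^{1,n}_0>\sqrt K\big)+\frac{C(\Lambda+\sqrt\Lambda)}{\log K}.
\]
Now let $n\to\infty$. By the law of large numbers conditionally on $(W,Z^1)$, a.s.\ $N^{1,n}_t\to(\varphi_\eps*\rho_t)(X^1_t)$ for all rational $t<\zeta^1$. By right-continuity, $S^\eps_T$ is a supremum over rational times. Fatou's lemma concludes the proof.
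\end{proof}

Let $S_t=\liminf_kS^{1/k}_t$, which is adapted and nondecreasing. Since $\varphi_{1/k}*\rho_0\to\rho_0$ a.e., Lemma~\ref{lem:tail} and Fatou's lemma give
\[
\PP(S_T>K)\le\int_{\{\rho_0\ge\sqrt K\}}\rho_0\,dx+\frac{C(\Lambda+\sqrt\Lambda)}{\log K}.
\]
Choose $K$ so large that the right side is at most $\alpha$. The filtration is right-continuous, so $\zeta'=\zeta\wedge\inf\{t:S_t>K\}$ is a stopping time, and $\PP(\zeta'<\zeta)\le\alpha$.

On $\{t<\zeta'\}$, the point $X_t$ belongs to the set
\[
E_t=\{x:\ \liminf_k\,(\varphi_{1/k}*\rho_t)(x)\le K\},
\]
which depends only on $W$. By the differentiation theorem for measures, $\varphi_{1/k}*\rho_t$ tends to $+\infty$ almost everywhere for the singular part of $\rho_t$. It tends Lebesgue-a.e.\ to the density of the absolutely continuous part. Hence
\[
\PP(X_t\in B,\ t<\zeta'\mid W)\le\rho_t(B\cap E_t)\le K|B|,
\]
which proves Proposition~\ref{prop:density}.

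\section{Proof of Proposition~\ref{prop:branch}}\label{sec:branch}

Assume \eqref{D} with $K\ge1$. For $x\in\R^d$ write $x^\pa=x_1$ and $x^\perp=(x_2,\dots,x_d)$, with $x^\perp=0$ if $d=1$. For a $d\times d$ matrix $B$, let $B^\circ$ be the matrix obtained by setting the entry $B_{11}$ to zero. We use the following finite measures on $[0,T]\times\R^d$:
\begin{gather*}
\lambda=|DF_t|\,dt,\qquad\lambda^\circ=|(DF_t)^\circ|\,dt,\qquad\lambda_s=|D^sF_t|\,dt,\qquad\lambda^\circ_s=|(D^sF_t)^\circ|\,dt,\\
\kappa(O)=\sum_{U\in\{X,Y\}}\EE\int_0^\zeta(h^2\ind_O)(t,U_t)\,dt .
\end{gather*}
The measure $\lambda^\circ$ controls all derivatives of $F$ except $D_1F_1$. The measures $\lambda_s,\lambda^\circ_s$ are the singular parts of $\lambda,\lambda^\circ$ with respect to $dt\,dx$. By \eqref{D}, $\kappa$ is absolutely continuous.

\subsection{The branching measure}

Let
\[
\tau=\inf\{t:X_t\ne Y_t\},\qquad\tau_\eps=\inf\{t:|X_t-Y_t|\ge\eps\},
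\]
and let $\nu$ be the law of $(\tau,X_\tau)$ restricted to $\{\tau<\infty\}$. We must show that $\nu=0$. On $\{\tau<\infty\}$ we have $\tau_\eps\downarrow\tau$ as $\eps\downarrow0$. Also $\tau_\eps\le\zeta$ whenever $\tau_\eps$ is finite.

Fix a compact set $\Sigma\subset[0,T]\times\R^d$ and $\eta>0$. Let $O_k$ be the open $k\eta$-neighbourhood of $\Sigma$ in $[0,T]\times\R^d$. We always take $\eps<\eta/3$. Let $\tau_O$ be the first time $t\ge\tau$ at which $(t,X_t)$ or $(t,Y_t)$ is outside $O_1$, and set
\[
I_\eps=(\tau,\ \tau_\eps\wedge\tau_O\wedge\zeta),\qquad E_\eps=\{\tau_\eps<\infty,\ \tau_\eps\le\tau_O\}.
\]
On $E_\eps$ we have $I_\eps=(\tau,\tau_\eps)$. If $(\tau,X_\tau)\in\Sigma$, then $\tau_O>\tau$, so $E_\eps$ holds for all small $\eps$. Thus
\begin{equation}\label{nuE}
\nu(\Sigma)\le\liminf_{\eps\to0}\PP(E_\eps).
\end{equation}
The intervals $I_\eps$ decrease to the empty set, and $|X-Y|\le\eps$ on $I_\eps$. By \eqref{h} and dominated convergence,
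\begin{equation}\label{noise}
\frac1{\eps^2}\,\EE\int_{I_\eps}|\sigma(t,X_t)-\sigma(t,Y_t)|^2\,dt\le2\,\EE\int_{I_\eps}\big(h^2(t,X_t)+h^2(t,Y_t)\big)\,dt\longrightarrow0 .
\end{equation}

\begin{lem}\label{lem:sing}
One has $\nu\le CK\lambda_s$.
\end{lem}

\begin{proof}
On $E_\eps$, the process $X-Y$ moves by more than $\eps/2$ within $I_\eps$. By Lemma~\ref{lem:move}, \eqref{sym} and \eqref{noise},
\[
\PP(E_\eps)\le C\sum_{U\in\{X,Y\}}\EE\int_{I_\eps}A_{2\eps}|DF_t|(U_t)\,dt+o(1).
\]
Write $|DF_t|=f_t\,dx+|D^sF_t|$. By \eqref{D}, the singular part contributes at most
\[
CK\int_{O_1}A_{2\eps}|D^sF_t|(x)\,dx\,dt\le CK\lambda_s(O_2).
\]
For the other part,
\[
\EE\int_{I_\eps}A_{2\eps}f_t(U_t)\,dt\le K\|A_{2\eps}f-c_df\|_{L^1([0,T]\times\R^d)}+c_d\,\EE\int_{I_\eps}f_t(U_t)\,dt .
\]
The first term tends to $0$ because $A_{2\eps}/c_d$ is an approximate identity. The second does by dominated convergence. Hence $\nu(\Sigma)\le CK\lambda_s(O_2)$. Let $\eta\to0$ and use the inner regularity of $\nu$.
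\end{proof}

The rest of the proof replaces the constant $CK$ by an arbitrarily small one.

\subsection{Crossings}

Fix $\theta\in(0,1/8]$. Let $Z=(X,Y,\zeta)$ and $\tilde Z=(\tilde X,\tilde Y,\tilde\zeta)$ be two triples. Choose a path $U$ of one of them and a path $U'$ of the other; there are eight such choices. Set $V=U-U'$ and
\begin{align*}
H&=\big\{t<\zeta\wedge\tilde\zeta:\ (t,U_t),(t,U'_t)\in O_2,\ \ 0\le V^\pa_t\le2\eps,\ \ |V^\perp_t|\le2\eps\big\},\\
H_\theta&=\big\{t\in H:\ V^\pa_t\le\theta\eps\big\}.
\end{align*}
Note that $|V|<3\eps$ on $H$. We say that $Z$ and $\tilde Z$ \emph{cross} if, for at least one choice,
\begin{itemize}
\item[(a)] $V^\perp$ moves by more than $\eps/2$ within $H$, or
\item[(b)] $V^\pa$ moves by more than $\theta\eps/2$ within $H_\theta$.
\end{itemize}

In the next estimate, $D_1F_1$ only appears with the small factor $\theta$.

\begin{lem}\label{lem:cross}
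If $Z,\tilde Z$ are two of the copies given by Lemma~\ref{lem:copies}, then
\[
\PP(Z\text{ and }\tilde Z\text{ cross})\le CK^2\eps^d\,\big(\theta\lambda+\lambda^\circ+\theta^{-2}\kappa\big)(O_3).
\]
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:move} to (a) and (b), for each choice of $U,U'$.

Condition on $W$ and on the copy containing $U$. By \eqref{D}, the probability that the other copy is not yet stopped at time $t$ and that $|U'_t-U_t|<3\eps$ is at most $CK\eps^d$. The same holds with $U$ and $U'$ exchanged. So the martingale terms in Lemma~\ref{lem:move} are at most
\[
\frac{C}{\theta^2}\,\EE\int_H\big(h^2(t,U_t)+h^2(t,U'_t)\big)\,dt\le\frac{CK\eps^d}{\theta^2}\,\kappa(O_2).
\]

By \eqref{D} and conditional independence, the law of $(U_t,U'_t)$ on $\{t<\zeta\wedge\tilde\zeta\}$ has a density bounded by $K^2$. With \eqref{transl}, the drift term for (a) is at most
\[
\frac{CK^2}{\eps}\int_{|v|<3\eps}\int_{O_2}|F^\perp(t,x+v)-F^\perp(t,x)|\,dx\,dt\,dv\le CK^2\eps^d\lambda^\circ(O_3).
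\]
For (b), $v$ ranges over the slab $\{0\le v^\pa\le\theta\eps,\ |v^\perp|\le2\eps\}$, of volume $C\theta\eps^d$. For such $v$, \eqref{transl} gives
\[
\int_{O_2}|F^\pa(t,x+v)-F^\pa(t,x)|\,dx\,dt\le\theta\eps\,\lambda(O_3)+C\eps\,\lambda^\circ(O_3).
\]
The drift term for (b) is thus at most
\[
\frac{CK^2}{\theta\eps}\;\theta\eps^d\;\eps\,(\theta\lambda+\lambda^\circ)(O_3)=CK^2\eps^d\,(\theta\lambda+\lambda^\circ)(O_3).\qedhere
\]
\end{proof}

Consider now the times at which the pair is open in the first direction:
\[
J_\eps=\{t\in I_\eps:\ |X^\pa_t-Y^\pa_t|>\eps/4\}.
\]
The following lemma is deterministic. Objects with a tilde refer to $\tilde Z$.

\begin{lem}\label{lem:geom}
If $t\in J_\eps\cap\tilde J_\eps$, $|X_t-\tilde X_t|\le\eps/8$ and $|Y_t-\tilde Y_t|\le\eps/8$, then $Z$ and $\tilde Z$ cross.
\end{lem}

\begin{proof}
Exchanging the two paths in both triples if necessary, we may assume that $Y^\pa_t-X^\pa_t>\eps/4$. Let
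\[
P=Y-\tilde X,\qquad\tilde P=\tilde Y-X,\qquad\text{so that}\quad P+\tilde P=(Y-X)+(\tilde Y-\tilde X).
\]
At time $t$, both $P^\pa$ and $\tilde P^\pa$ exceed $\eps/8$, and both $|P|$ and $|\tilde P|$ are at most $9\eps/8$. At time $s_0=\tau\wedge\tilde\tau<t$, we have $P+\tilde P=0$, so $\min(P^\pa,\tilde P^\pa)\le0$. On $[s_0,t]$ we have $|P+\tilde P|\le2\eps$.

Let $s_1$ be the last time in $[s_0,t]$ at which $\min(P^\pa,\tilde P^\pa)=0$. On $[s_1,t]$, the functions $P^\pa$ and $\tilde P^\pa$ are nonnegative and their sum is at most $2\eps$. So both lie in $[0,2\eps]$. Choose $V\in\{P,\tilde P\}$ with $V^\pa_{s_1}=0$.

The triple that separates first has both its paths in $O_1$ during $[s_0,t]$, and $V$ involves one of them. Since $3\eps<\eta$, every $s\in[s_1,t]$ with $|V^\perp_s|\le2\eps$ therefore belongs to $H$.

Suppose that $|V^\perp|$ exceeds $2\eps$ somewhere in $[s_1,t]$. Between the last time at which it equals $2\eps$ and time $t$, the path $V^\perp$ moves by at least $7\eps/8$ within $H$. So (a) holds.

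Otherwise $[s_1,t]\subset H$. Since $V^\pa_t>\eps/8\ge\theta\eps$, there is a first time $s_2\in(s_1,t)$ at which $V^\pa=\theta\eps$. Then $[s_1,s_2]\subset H_\theta$, and (b) holds.
\end{proof}

\subsection{The estimate in fixed coordinates}

\begin{lem}\label{lem:fixed}
For every $\delta\in(0,1)$,
\begin{equation}\label{fixed}
\nu\le CK^2\big(\delta^{1/d}\lambda_s+\delta^{-1}\lambda^\circ_s\big).
\end{equation}
The constant $C$ depends only on $d$.
\end{lem}

\begin{proof}
Call $(w,z)$ \emph{good} if $\QQ_w(\{\tilde z:\ z\text{ and }\tilde z\text{ cross}\})\le\delta\eps^d$. Let $G$ be the event that $(W,Z)$ is good. By Lemma~\ref{lem:cross} and Markov's inequality,
\begin{equation}\label{bad}
\PP(G^c)\le CK^2\delta^{-1}\big(\theta\lambda+\lambda^\circ+\theta^{-2}\kappa\big)(O_3).
\end{equation}

\emph{Good open pairs are sparse.} Fix $U\in\{X,Y\}$ and set
\[
m_t=\PP\big(\{U_t\in\cdot\}\cap G\cap\{t\in J_\eps\}\big).
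\]
We claim that
\begin{equation}\label{sparse}
m_t(B(x,2\eps))\le C\delta\eps^d\qquad\text{for all $t$ and $x$}.
\end{equation}
Fix $w$, and consider the triples $z$ such that $(w,z)$ is good, $t\in J_\eps$ and $|U_t-x|<2\eps$. For them, $(X_t,Y_t)\in B(x,3\eps)^2$. Partition $B(x,3\eps)^2$ into $C$ Borel sets of diameter at most $\eps/8$, and sort the triples into classes according to $(X_t,Y_t)$. If a class contains some $z$, then by Lemma~\ref{lem:geom} every member of the class crosses $z$. Since $(w,z)$ is good, the class has $\QQ_w$-measure at most $\delta\eps^d$. Summing over the classes and integrating in $w$ gives \eqref{sparse}.

By \eqref{D} we also have $m_t\le K\,dx$. Split the integral defining $A_{2\eps}m_t(x)$ at distance $\delta^{1/d}\eps$ from $x$. Using the density bound inside and \eqref{sparse} outside, we get
\[
A_{2\eps}m_t(x)\le CK\delta^{1/d}+C\delta^{(1-d)/d}\,\delta\le CK\delta^{1/d}.
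\]
Moreover $A_{2\eps}m_t(x)=0$ unless $(t,x)\in O_2$. The kernel of $A_{2\eps}$ is even, so
\begin{equation}\label{gain}
\EE\Big[\ind_G\int_{J_\eps}A_{2\eps}|DF_t|(U_t)\,dt\Big]=\int A_{2\eps}m_t(x)\,\lambda(dt,dx)\le CK\delta^{1/d}\lambda(O_2).
\end{equation}

\emph{The probability of opening.} On $E_\eps$ we have $|X-Y|=\eps$ at time $\tau_\eps$, so $|X^\perp-Y^\perp|$ or $|X^\pa-Y^\pa|$ exceeds $\eps/2$ at that time. Hence $E_\eps\subset E^\perp\cup E^\pa$, where
\begin{align*}
E^\perp&=\{X^\perp-Y^\perp\text{ moves by more than $\eps/2$ within }I_\eps\},\\
E^\pa&=\{X^\pa-Y^\pa\text{ moves by more than $\eps/4$ within }J_\eps\}.
\end{align*}
Apply Lemma~\ref{lem:move} together with \eqref{sym} and \eqref{noise}. For $E^\perp$, only $DF^\perp$ is involved, and \eqref{D} gives
\[
\PP(E^\perp)\le CK\lambda^\circ(O_2)+o(1).
\]
For $E^\pa$, \eqref{gain} gives
\[
\PP(G\cap E^\pa)\le CK\delta^{1/d}\lambda(O_2)+o(1).
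\]
Add \eqref{bad} to these two bounds, use \eqref{nuE}, and let $\eta\to0$. As $\Sigma$ is an arbitrary compact set, we obtain the inequality between measures
\[
\nu\le CK^2\Big(\delta^{1/d}\lambda+\delta^{-1}\big(\theta\lambda+\lambda^\circ+\theta^{-2}\kappa\big)\Big).
\]
By Lemma~\ref{lem:sing}, $\nu$ is singular. We may therefore replace the right side by its singular part, which removes $\kappa$. Letting $\theta\to0$ then gives \eqref{fixed}.
\end{proof}

\subsection{Changing coordinates}

Write $D^sF_t\,dt=\Theta\,\lambda_s$, where $\Theta$ is a Borel matrix field with $|\Theta|=1$. By Lemma~\ref{lem:sing}, $\nu=\psi\,\lambda_s$ for some Borel $\psi\geq0$. Alberti's theorem \cite{Al} states that for $f\in BV_\loc(\R^d;\R^d)$ the matrix $dD^sf/d|D^sf|$ has rank one $|D^sf|$-a.e. Applied to $F_t$ for a.e.\ $t$, it shows that $\Theta$ has rank one $\lambda_s$-a.e.

Let $L$ be a matrix with $|\det L|=1$. Then $(LX,LY,\zeta)$ is a stopped pair for the coefficients $LF(t,L^{-1}y)$ and $L\sigma(t,L^{-1}y)$. It satisfies \eqref{D} with the same $K$, and \eqref{h} with a multiple of $h(t,L^{-1}y)$. Its branching measure is the image of $\nu$ under $(t,x)\mapsto(t,Lx)$. The singular derivative of its drift is the image of $L\Theta L^{-1}\lambda_s$ under the same map. Lemma~\ref{lem:fixed}, applied to this pair, gives
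\begin{equation}\label{conj}
\psi\le CK^2\Big(\delta^{1/d}\,|L\Theta L^{-1}|+\delta^{-1}\,|(L\Theta L^{-1})^\circ|\Big)\qquad\lambda_s\text{-a.e.}
\end{equation}
Use this for a countable dense set of $(L,\delta)$. The right side is continuous in $(L,\delta)$, so at $\lambda_s$-a.e.\ point \eqref{conj} holds for all $L$ and $\delta$ at once.

Fix such a point, at which $\Theta$ has rank one. There are two cases.

If $\operatorname{tr}\Theta\ne0$, then $\Theta$ is similar to $(\operatorname{tr}\Theta)\,e_1\otimes e_1$, and the conjugating matrix can be scaled so that $|\det L|=1$. For this $L$, the last term in \eqref{conj} vanishes. Letting $\delta\to0$ gives $\psi=0$.

If $\operatorname{tr}\Theta=0$, then $d\ge2$ and $\Theta$ is similar to $s\,e_1\otimes e_2$ for every $s>0$, again with $|\det L|=1$. Taking $\delta=1/2$ and letting $s\to0$ gives $\psi=0$.

Hence $\nu=0$, which proves Proposition~\ref{prop:branch}.

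\section{Proof of Corollary~\ref{cor:max}}\label{sec:max}

Under the assumptions of the corollary, locally bounded marginals are admissible (see the Appendix), and \eqref{growth} holds for every $u$. By Theorem~\ref{thm:main}, we only need to construct a bounded solution to \eqref{pde}.

Extend $F$, $a$ and $c$ by $0$ for $t\notin[0,T]$, and let $\chi_n$ be a standard mollifier in $(t,x)$. Set $F_n=F*\chi_n$, $a_n=a*\chi_n+\mathrm{Id}/n$ and $c_n=c*\chi_n$. Condition \eqref{div} is linear, so $\nabla^2:a_n-\nabla\cdot F_n\le c_n(t)$. The coefficients $F_n$ and $(2a_n)^{1/2}$ are smooth and grow at most linearly, uniformly in $n$. They define non-exploding diffusions with initial law $u^0$, whose laws are tight by \eqref{moments}. Let $u_n$ be their marginals.

Kill the $n$-th diffusion when it leaves $B_R$. Its density then solves the uniformly parabolic equation
\[
\partial_tv=a_n:\nabla^2v+(2\nabla\cdot a_n-F_n)\cdot\nabla v+(\nabla^2:a_n-\nabla\cdot F_n)\,v
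\]
in $B_R$, with zero boundary values. The maximum principle gives $v\le e^{\|c\|_{L^1}}\|u^0\|_{L^\infty}$. Letting $R\to\infty$, the same bound holds for $u_n$.

Along a subsequence, $u_n(t)$ converges weakly for every $t$ to a weakly continuous curve $u$ of probability measures. By the uniform bound, the convergence is also weak-$*$ in $L^\infty$. Since $F_n\to F$ and $a_n\to a$ in $L^1_\loc$, the limit $u$ is a bounded solution to \eqref{pde}.

\section*{Appendix: Proof of Theorem~\ref{thm:intro}}

The assumptions imply \eqref{standing}. The kernel of $A_\eps$ has integral $c_d$, and $M$ is bounded on $L^{2p}$. So for $\eps\le1$, H\"older's inequality gives
\begin{align*}
\int_{B_R}A_\eps|DF_t|\,du_t&\le c_d\,\|DF_t\|_{L^p(B_{R+1})}\,\|u_t\|_{L^{p'}(B_R)},\\
\int_{B_R}(M|\nabla\sigma_t|)^2\,du_t&\le C_{d,p}\,\|\nabla\sigma_t\|^2_{L^{2p}(B_{R+1})}\,\|u_t\|_{L^{p'}(B_R)}.
\end{align*}
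For $p=1$, the norm of $DF_t$ is to be read as $|DF_t|(B_{R+1})$. The terms $|F|$ and $|\sigma|^2$ are bounded in the same way. By H\"older's inequality in time, every family of probability densities in $L^{q'}_t(L^{p'}_\loc)$ is admissible. So (ii) follows from Theorem~\ref{thm:main}(ii).

For (i), the $X^n$ are strong solutions, because their coefficients are smooth with linear growth. Since $|\{u_n(t,\cdot)>N\}|\le1/N$,
\[
\int_0^T\!\!\int_{B_R}u_n\ind_{u_n>N}\,dx\,dt\le N^{-1/p}\int_0^T\|u_n(t,\cdot)\|_{L^{p'}(B_R)}\,dt .
\]
By \eqref{moments}, the mass of $u_n$ outside $B_R$ is uniformly small for large $R$. Hence $(u_n)$ is uniformly integrable. Its weak limit points satisfy the same bounds in $L^{q'}_t(L^{p'}_\loc)$, so they are admissible. Theorem~\ref{thm:main}(iii) gives the convergence in probability to a solution $X$, which is strong as a limit of strong solutions.

If $F_n,\sigma_n$ are uniformly bounded, then $\sup_t|X^n_t-\xi|$ is bounded in $L^k(\Omega)$ for every $k<\infty$, by the Burkholder--Davis--Gundy inequality. The convergence therefore holds in every such $L^k(\Omega)$.

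\end{document}
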